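\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Hitting every rectifiable curve]{Random covering sets that hit every rectifiable curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the set of points of $\T^d$, $d\ge2$, that lie in infinitely many of a sequence of independent, uniformly placed balls with diameters $l_n\downarrow0$. We prove that, almost surely, $E$ meets all rectifiable curves simultaneously if and only if $\sum_n n\,l_n^{2d}=\infty$. For every $1\le m<d$ we also find the necessary and sufficient condition for the complement of $E$ to be purely $m$-unrectifiable. The cases $m=1$, $m=2$ and $m\ge3$ lead to three different series. No regularity of $(l_n)$ is assumed.
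\end{abstract}

\maketitle

\section{Introduction}

Fix $d\ge2$ and a non-increasing sequence $(l_n)$ in $(0,1)$ that tends to zero. Let $\xi_1,\xi_2,\ldots$ be independent uniform points of the torus $\T^d$, and let $G_n$ be the open ball with centre $\xi_n$ and diameter $l_n$. The associated random covering set is
\[E=\limsup_{n\to\infty}G_n\,.\]
Two basic questions about $E$ have exact answers. It has full Lebesgue measure almost surely if and only if $\sum_n l_n^d=\infty$. The condition for $E$ to be the whole torus was found by Shepp \cite{Sh} on the circle, and recently by Zhou \cite{Zh} in higher dimensions.

Hitting probabilities give finer information on the size of $E$. Write $\alpha$ for the almost sure Hausdorff dimension of $E$. Building on the work of Li, Shieh and Xiao \cite{LSX}, Li and Suomala \cite{LS} showed that an analytic set $F$ satisfies
\begin{equation}\label{hitting}
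\PP(E\cap F\ne\emptyset)=
\begin{cases}0&\text{if }\dim_P F<d-\alpha,\\ 1&\text{if }\dim_H F>d-\alpha,\end{cases}
\end{equation}
where $\dim_P$ and $\dim_H$ are the packing and Hausdorff dimensions. See \cite{JJKLSX} for other spaces and other shapes. In particular, a given curve is hit almost surely once $\alpha>d-1$.

The exceptional event in \eqref{hitting} depends on $F$. To describe the geometry of a single realisation of $E$, one has to exchange the quantifiers and ask whether $E$ hits all members of a family at once. For finite-dimensional families, intersections with random fractals were studied systematically by Shmerkin and Suomala \cite{SS}. For the family of all rectifiable curves, the closest earlier results concern Mandelbrot's fractal percolation, where a fixed positive proportion of cubes is removed at each scale. Chayes \cite{Ch} proved that its planar crossings have box dimension greater than one; see also Orzechowski \cite{Or}. Buczolich, J\"arvenp\"a\"a, J\"arvenp\"a\"a, Keleti and P\"oyht\"ari \cite{BJJKP} proved, among other things, that it is purely $m$-unrectifiable for all $m$. Recent related work includes \cite{Bu,GGJ,IV}. When the removed proportion varies with the scale, Chayes, Pemantle and Peres \cite{CPP} showed that a planar limit set of zero area has no directed crossing.

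For random balls, a fixed proportion per scale corresponds to $l_n^d\asymp1/n$. We locate the exact threshold, which turns out to lie strictly between this regime and the threshold for full measure. A curve will always mean a non-constant one.

\begin{theorem}\label{thm:curves}
If $\sum_n n\,l_n^{2d}=\infty$, then almost surely $E$ meets every rectifiable curve. If $\sum_n n\,l_n^{2d}<\infty$, then almost surely some rectifiable curve is disjoint from $E$.
\end{theorem}

In the divergent case, $E$ even contains almost all of every rectifiable curve. This stronger property has an exact criterion in each dimension. Define
\[
S_1=\sum_n n\,l_n^{2d},\qquad
S_2=\sum_n\frac{l_n^d}{\log\big(e+1/(n\,l_n^d)\big)},\qquad
S_m=\sum_n l_n^d\quad(m\ge3).
\]
Recall that a set is $m$-rectifiable if, up to a set of zero Hausdorff measure $\cH^m$, it is covered by countably many Lipschitz images of $\R^m$.

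\begin{theorem}\label{thm:main}
Let $1\le m<d$.
\begin{enumerate}
\item If $S_m=\infty$, then almost surely $\cH^m(F\setminus E)=0$ for every $m$-rectifiable set $F$. In other words, $\T^d\setminus E$ is purely $m$-unrectifiable.
\item If $S_m<\infty$, then almost surely there is a compact $m$-rectifiable set $F$ with $\cH^m(F)>0$ and $E\cap F=\emptyset$.
\end{enumerate}
\end{theorem}

The three conditions are distinct, as the following examples show.

\begin{cor}\label{cor}
Suppose that $l_n^d=n^{-1}(\log n)^{-a}$ for large $n$. Then, almost surely, $E$ has full measure if and only if $a\le1$, and it meets every rectifiable curve if and only if $a\le1/2$.

Suppose that $d\ge3$ and $l_n^d=(n\log n)^{-1}(\log\log n)^{-b}$ for large $n$. Then, almost surely, $E$ has full measure if and only if $b\le1$, and its complement is purely $2$-unrectifiable if and only if $b\le0$.
\end{cor}

\begin{rem}
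The three series reflect the capacity of a ball in $\R^m$. Suppose that the balls of one size fill a small proportion $\lambda$ of space. The Dirichlet energy per unit area that an $m$-dimensional surface needs in order to bend around them is of order $\lambda^2$, $\lambda/\log(1/\lambda)$ or $\lambda$, according as $m=1$, $m=2$ or $m\ge3$. The proofs show that these costs add up over the scales, even for a surface chosen with full knowledge of the balls.

Several ingredients are classical in spirit. The square sum for curves recalls the travelling salesman theorem of Jones \cite{Jo}, and Lemma \ref{lem:bends} is a discrete relative of Maz'ya's capacitary inequality \cite{Maz}. Entropy of function classes was played against random points in \cite{ADHT}. The recursive definition of bad squares below follows an idea of Chayes, Chayes and Durrett \cite{CCD}.

Multiplying all $l_n$ by a constant does not affect the convergence of $S_m$. Hence both theorems hold for translates of any sets whose inradius and diameter are comparable to $l_n$. For $m\ge2$, the set in Theorem \ref{thm:main}(2) is a subset of positive measure of a Lipschitz surface; we do not claim that a whole surface avoids $E$.
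\end{rem}

\section{Proofs}

The letters $c$ and $C$ denote positive constants that may change from line to line, and $\cL$ is Lebesgue measure. Put
\[\varphi_1(t)=t,\qquad \varphi_2(t)=\frac1{\log(e+1/t)},\qquad \varphi_m(t)=1\quad(m\ge3),\]
and $\Phi_m(t)=t\varphi_m(t)$, with $\Phi_m(0)=0$. Then $S_m=\sum_n l_n^d\varphi_m(nl_n^d)$. Each $\varphi_m$ is non-decreasing and satisfies $\varphi_m(2t)\le2\varphi_m(t)$, so
\begin{equation}\label{doubling}
\Phi_m(st)\le s\Phi_m(t)\quad(s\le1),\qquad \varphi_m(st)\le2s\varphi_m(t)\quad(s\ge1).
\end{equation}

Let $r_k=2^{-k}$. We say that $G_n$, or its centre, has \emph{scale} $k$ if $r_k\le l_n/2<2r_k$. Let $n_k$ be the number of balls of scale $k$, and let $\lambda_k=n_kr_k^d$. If $(\lambda_k)$ is bounded, we define
\[\Lambda_k=\max_j2^{-|j-k|/2}\lambda_j,\qquad \cK=\{k:\Lambda_k=\lambda_k\}.\]
Note that
\begin{equation}\label{slow}
\Lambda_j\le2^{|j-k|/2}\Lambda_k\quad\text{and}\quad\Lambda_k\ge c2^{-k/2}.
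\end{equation}

\begin{lemma}\label{lem:series}
If $(\lambda_k)$ is bounded, then $\sum_k\Phi_m(\Lambda_k)\le C\sum_{k\in\cK}\Phi_m(\lambda_k)$. In general, $S_m<\infty$ if and only if $\sum_k\Phi_m(\lambda_k)<\infty$.
\end{lemma}

\begin{proof}
If $j$ attains the maximum that defines $\Lambda_k$, then $\Lambda_j\le\lambda_j$ by \eqref{slow}, so $j\in\cK$. Thus \eqref{doubling} gives $\Phi_m(\Lambda_k)\le\sum_{j\in\cK}2^{-|j-k|/2}\Phi_m(\lambda_j)$, and the first claim follows.

At least half of the indices $n$ of scale $k$ satisfy $n\ge n_k/2$, and hence $nl_n^d\ge\lambda_k$. Therefore $S_m\ge\frac12\sum_k\Phi_m(\lambda_k)$. Conversely, if the last series converges, then $(\lambda_k)$ is bounded, and every index $n$ of scale $k$ satisfies
\[nl_n^d\le4^d\sum_{j\le k}2^{-(k-j)d}\lambda_j\le C\Lambda_k.\]
Hence $S_m\le C\sum_k\Phi_m(\Lambda_k)<\infty$.
\end{proof}

We begin with the divergent case. For $L\in\N$, let $\Lip_L$ be the class of $L$-Lipschitz maps $f\colon\T^m\to\R^{d-m}$ with $|f|\le L$. Let $\cQ_i$ be the family of half-open dyadic cubes of $\T^m$ of side $2^{-i}$. We expand $f$ in periodised, compactly supported $C^2$ wavelets:
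\[f=\int f+\sum_{i\ge0}\sum_{P\in\cQ_i}\sum_{\nu=1}^{2^m-1}c_{P,\nu}\psi_{P,\nu}.\]
The normalisation is such that $\|\psi_{P,\nu}\|_2^2=\cL(P)$. Then $|\psi_{P,\nu}|\le C$, and $\psi_{P,\nu}$ vanishes outside the $C2^{-i}$-neighbourhood of $P$. Write $c_P=(c_{P,\nu})_\nu$, let $f_j$ be the partial sum over $i<j$ (including the constant term), and set
\[e_i=2^{-i(m-2)}\sum_{P\in\cQ_i}|c_P|^2,\qquad \tilde e_j=\sum_{i\ge0}2^{-|i-j|/2}e_i.\]
We use two standard facts \cite[Chapter 3]{Me}, \cite[Chapter 9]{Da}. For $f\in\Lip_L$,
\begin{equation}\label{wavelet}
\|f-f_j\|_\infty\le CL2^{-j}\qquad\text{and}\qquad\sum_ie_i\le C\|\nabla f\|_2^2<\infty.
\end{equation}
In particular $\sum_j\tilde e_j<\infty$. For $P\in\cQ_i$, put $\omega(P)=\sup_P|f_{i+1}-f_i|$. The supports of the wavelets of one level have bounded overlap, so
\begin{equation}\label{omega}
\sum_{P\in\cQ_i}\omega(P)^2\le C2^{i(m-2)}e_i.
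\end{equation}

\begin{lemma}\label{lem:net}
Let $j\ge0$ and $0<r<1$. There is a family of at most $(CL/r)^d\exp(C_12^{mj})$ continuous maps with the following property. If $f\in\Lip_L$ and $\tilde e_j\le(2^jr)^2$, then $\|f_j-g\|_\infty\le r/8$ for some member $g$ of the family. Here $C$ and $C_1$ depend only on $d$.
\end{lemma}

\begin{proof}
Let $1\le p\le j$ and $i=j-p$. Since $e_i\le2^{p/2}\tilde e_j$,
\[\sum_{P\in\cQ_i}|c_P|^2\le2^{mi}2^{5p/2}r^2.\]
Round every real coefficient of level $i$ towards zero to a multiple of $\eta2^{-p}r$, and round the coordinates of $\int f$ to multiples of $\eta r$. If $\eta=\eta(d)$ is small, this changes $f_j$ by at most $r/8$.

The rounded coefficients of level $i$ are described by an integer vector of dimension $D\asymp2^{mi}$ and of norm at most $C2^{3p}\sqrt D$. By comparing volumes, there are at most $(C2^{3p})^D$ such vectors. Since $\sum_{p\ge1}p2^{m(j-p)}\le C2^{mj}$, the claim follows.
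\end{proof}

For the next two lemmas, assume that $\lambda_k\le1$ for all $k$, and let $R\ge1$ be a parameter. For $k\in\cK$, define the integer $j_k\le k$ and the number $M_k=2^{mj_k}$ by
\begin{equation}\label{jk}
RM_k\le\lambda_kr_k^{-m}<2^mRM_k.
\end{equation}
Thus an $m$-dimensional cube of side $2^{-j_k}$ meets about $R$ balls of scale $k$ on average. By \eqref{slow}, we have $j_{k'}-j_k>(k'-k)/2-1$ for $k<k'$ in $\cK$. Hence $j_k\ge k/2-C$, and $j_k$ takes no value more than twice. We ignore the finitely many $k$ with $j_k<0$. For each $f\in\Lip_L$, it follows that
\begin{equation}\label{esum}
\sum_{k\in\cK}\tilde e_{j_k}<\infty.
\end{equation}
We call $k\in\cK$ \emph{regular for $f$} if $\tilde e_{j_k}\le(2^{j_k}r_k)^2$.

\begin{lemma}\label{lem:tubes}
For each $\theta>0$ there is $R=R(d,\theta)$ such that, almost surely, the following holds for all large $k\in\cK$ and all $f\in\Lip_L$ for which $k$ is regular. For all but at most $\theta M_k$ cubes $Q\in\cQ_{j_k}$, there is a centre $(x_Q,y_Q)$ of scale $k$ with
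\[x_Q\in Q\qquad\text{and}\qquad|y_Q-f_{j_k}(x_Q)|<r_k/4.\]
\end{lemma}

\begin{proof}
Let $g$ belong to the family of Lemma \ref{lem:net} with $j=j_k$ and $r=r_k$. The $M_k$ tubes
\[\{(x,y)\in\T^d:x\in Q,\ |y-g(x)|<r_k/8\},\qquad Q\in\cQ_{j_k},\]
are disjoint, and each has volume $c_1r_k^{d-m}/M_k$, where $c_1=c_1(d,m)>0$. By \eqref{jk}, the probability that more than $\theta M_k$ of them contain no centre of scale $k$ is at most
\[2^{M_k}\big(1-c_1\theta r_k^{d-m}\big)^{n_k}\le\exp\big((1-c_1\theta R)M_k\big).\]
Choose $R$ with $c_1\theta R\ge C_1+2$. The probability that this happens for some $g$ is then at most $(CL/r_k)^de^{-M_k}$. Since $M_k\ge c2^{k/2}$, the Borel--Cantelli lemma completes the proof.
\end{proof}

The next lemma is deterministic. It limits how often a graph can escape the balls found above by bending.

\begin{lemma}\label{lem:bends}
Let $f\in\Lip_L$. For $k\in\cK$, call $Q\in\cQ_{j_k}$ \emph{bent} if $|f-f_{j_k}|\ge r_k/4$ at some point of $Q$, and let $b_k$ be the number of bent cubes. Then
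\[\sum_{k\in\cK}b_k\,r_k^m\varphi_m(\lambda_k)<\infty.\]
\end{lemma}

\begin{proof}
By \eqref{wavelet}, there is an integer $a\ge1$ such that $\|f-f_{k+a}\|_\infty\le r_k/8$ for all $k$. Every bent cube $Q$ therefore contains a chain of nested cubes $P_i\in\cQ_i$, $j_k\le i<k+a$, with
\begin{equation}\label{chain}
\sum_i\omega(P_i)\ge r_k/8.
\end{equation}
For fixed $k$, the chains of different bent cubes have no member in common.

Let $m=1$. By the Cauchy--Schwarz inequality, $r_k^2\le C\sum_i2^{(i-j_k)/2}\omega(P_i)^2$. Summing over the bent cubes and using \eqref{omega}, we get
\[b_kr_k^2\le C\sum_{i\ge j_k}2^{(i-j_k)/2}2^{-i}e_i\le C2^{-j_k}\tilde e_{j_k}.\]
Since $\lambda_k\le C2^{j_k}r_k$, this gives $b_kr_k\lambda_k\le C\tilde e_{j_k}$, and \eqref{esum} applies.

Let $m\ge2$, and put
\[T_k=\sum_{j_k\le i<k+a}2^{i(m-2)},\qquad t_k=r_k/T_k.\]
Then $T_k\asymp\log(e+1/\lambda_k)$ if $m=2$, and $T_k\asymp r_k^{2-m}$ if $m\ge3$. In both cases $t_k\asymp r_k^{m-1}\varphi_m(\lambda_k)$. By \eqref{doubling} and \eqref{slow}, we have $t_{k'}\le C2^{-(k'-k)/2}t_k$ for $k<k'$ in $\cK$. Consequently,
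\begin{equation}\label{geom}
\sum_{k\in\cK:\ t_k\le u}t_k\le Cu\qquad\text{for all }u>0.
\end{equation}
Call $P\in\cQ_i$ \emph{$k$-heavy} if $16\,\omega(P)\ge t_k2^{i(m-2)}$. The cubes that are not $k$-heavy contribute at most $t_kT_k/16=r_k/16$ to \eqref{chain}. Hence $b_kr_k\le16\sum_{P\ k\text{-heavy}}\omega(P)$. We multiply by $t_k$, sum over $k$, and apply \eqref{geom} to each $P$. This yields
\[\sum_{k\in\cK}b_kr_kt_k\le C\sum_i\sum_{P\in\cQ_i}2^{-i(m-2)}\omega(P)^2\le C\sum_ie_i<\infty.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Up to an $\cH^m$-null set, an $m$-rectifiable set is covered by countably many $C^1$ submanifolds \cite[Chapter 15]{Mat}. Each of these is locally a graph over a coordinate $m$-plane. After cutting into small pieces, extending, and permuting the coordinates, we only need to consider graphs of maps in $\bigcup_L\Lip_L$.

Deleting balls makes $E$ smaller, so we may keep at most $2^{kd}$ balls of scale $k$. Then $\lambda_k\le1$, and Lemma \ref{lem:series} gives $\sum_{k\in\cK}\Phi_m(\lambda_k)=\infty$. Fix $L\in\N$ and a rational $\theta>0$, and work on the event of Lemma \ref{lem:tubes}. For $f\in\Lip_L$ and $k_0\in\N$, let $A$ be the closed set of $x\in\T^m$ such that $(x,f(x))$ lies in no ball of scale at least $k_0$. It suffices to prove that $\cL(A)<2\theta$. Suppose that this fails.

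If $k\in\cK$ is not regular for $f$, then \eqref{jk} gives
\[\tilde e_{j_k}>(2^{j_k}r_k)^2\ge c\lambda_k^{2/m}\ge c\,\Phi_m(\lambda_k).\]
In view of \eqref{esum}, the sum of $\Phi_m(\lambda_k)$ over the regular $k$ is therefore infinite.

Let $k\ge k_0$ be large and regular. At least $2\theta M_k$ cubes of $\cQ_{j_k}$ meet $A$. So at least $\theta M_k$ cubes $Q$ meet $A$ and have a centre $(x_Q,y_Q)$ as in Lemma \ref{lem:tubes}. Let $h_k$ be the number of these cubes that are not bent. Then $b_k+h_k\ge\theta M_k$, and \eqref{jk} yields
\begin{equation}\label{contra}
c\,\Phi_m(\lambda_k)\le b_kr_k^m\varphi_m(\lambda_k)+h_kr_k^m.
\end{equation}

Choose $a\in\N$ with $(1+L)\sqrt m\,2^{-a}\le1/2$. If $Q$ is counted by $h_k$, then $|y_Q-f(x_Q)|<r_k/2$. Hence the graph of $f$ over the cube of $\cQ_{k+a}$ containing $x_Q$ lies inside a ball of scale $k$. This cube is disjoint from $A$, so it is contained in a maximal dyadic cube $W$ disjoint from $A$. Since $Q$ meets $A$, we have $W\subset Q$. A given $W$ thus arises at most once for each $k$, and only when $r_k^m\le2^{am}\cL(W)$. The maximal cubes are pairwise disjoint, whence
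\[\sum_kh_kr_k^m\le C\sum_W\cL(W)\le C.\]
Together with Lemma \ref{lem:bends}, this shows that the right-hand side of \eqref{contra} is summable over the regular $k$. This is a contradiction.
\end{proof}

We turn to the construction of curves, and assume for now that $S_1<\infty$. The curve will lie in the square $[0,1)^2\times\{0\}^{d-2}$, which we identify with $[0,1)^2$. The result of \cite{CPP} suggests that it cannot in general be a graph, so we work with arbitrary polygonal paths.

Let $N$ be a large absolute integer constant, to be fixed in Lemma \ref{lem:step}, and let $s_k=N^{-k}$. A ball $G_n$ has \emph{level} $k$ if $s_{k+1}<l_n\le s_k$. Let $\nu_k$ be the number of such balls. To gain independence, extend their centres to an infinite sequence of independent uniform points, and keep the first $\Pi_k$ of these. Here the $\Pi_k$ are independent Poisson variables with means $2(\nu_k+k)$. Almost surely $\Pi_k\ge\nu_k$ for all large $k$, so that all the original centres of large level are kept. By Fubini's theorem, the auxiliary randomness does not affect the final conclusion.

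Squares of level $k$ are the half-open $N$-adic squares of side $s_k$ in $[0,1)^2$. Such a square $Q$ is \emph{marked} if one of the kept points of level $k$ lies in $Q\times(-s_k,s_k)^{d-2}$. All marks are independent. A square of level $k$ is marked with probability at most $u_k=2^{d-1}(\nu_k+k)s_k^d$. Each level involves a bounded number of scales, so $\sum_ku_k^2<\infty$ by Lemma \ref{lem:series}.

The family of \emph{bad} squares is the smallest family that contains every marked square and every square with at least two bad children. The remaining squares are \emph{good}. Let $p_k$ be the probability that a given square of level $k$ is bad. Let $\cF_k$ be the finite $\sigma$-algebra that records which squares of level at most $k$ are bad.

\begin{lemma}\label{lem:bad}
We have $\sum_kp_k^2<\infty$. For large $k$, conditionally on $\cF_k$, the events ``$Q$ has a bad child'' are independent as $Q$ ranges over the good squares of level $k$, and each has probability at most $2N^2p_{k+1}$.
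\end{lemma}

\begin{proof}
Let $p_k^{(t)}$ be the probability that a square of level $k$ is bad on account of the marks of levels $k,\ldots,k+t$. Then $p_k^{(t)}\uparrow p_k$, $p_k^{(0)}\le u_k$, and
\[p_k^{(t+1)}\le u_k+N^4\big(p_{k+1}^{(t)}\big)^2.\]
For large $k$ we have $u_k\le N^{-4}/4$, and induction on $t$ gives $p_k\le N^{-4}/2$. It follows that $p_k\le u_k+p_{k+1}/2$. Hence $p_k\le\sum_{i\ge0}2^{-i}u_{k+i}$, which proves the first claim.

The status of a square depends only on its own mark and on the marks of its descendants. Moreover, the statuses at levels below $k$ are determined by the statuses at level $k$ and the marks at levels below $k$. Given $\cF_k$, the configurations inside distinct squares of level $k$ are therefore independent, and each is conditioned only on the status of its own square. A good square then has a bad child with probability at most $N^2p_{k+1}/(1-p_k)$.
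\end{proof}

Call a path \emph{$k$-safe} if its distance from every bad square of level $k$ is at least $20s_k$. We write $|\gamma|$ for the length of a path $\gamma$.

\begin{lemma}\label{lem:step}
Let $N$ be a sufficiently large absolute constant, and let $k$ be large. Let $\gamma\subset[1/4,3/4]^2$ be an $\cF_k$-measurable $k$-safe polygonal path whose endpoints are at least $2s_k$ apart. Then there is an $\cF_{k+1}$-measurable $(k+1)$-safe polygonal path $\tilde\gamma$ such that $\tilde\gamma$ lies within distance $6s_k$ of $\gamma$, its endpoints lie within distance $s_k$ of those of $\gamma$, and
\[\EE\big(|\tilde\gamma|\mid\cF_k\big)\le(1+Cp_{k+1}^2)|\gamma|.\]
\end{lemma}

\begin{proof}
We condition on $\cF_k$ and rescale so that $s_k=1$. An \emph{obstacle} is a bad square of level $k+1$; it has side $1/N$.

\emph{Step 1: straightening.} Choose points $z_0,\ldots,z_M$ in order along $\gamma$, starting and ending at its endpoints, such that $|z_i-z_{i-1}|\le10$ and $M$ is as small as possible. By minimality, $|z_i-z_j|>10$ whenever $|i-j|\ge2$. Let $\sigma$ be the path formed by the segments $I_i=[z_{i-1},z_i]$. It lies within distance $5$ of $\gamma$, and $|\sigma|\le|\gamma|$. Two consecutive segments have total length greater than $10$, so $M\le|\gamma|/5+1\le|\gamma|$.

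If $|i-j|\ge3$, then $I_i$ and $I_j$ are more than $7$ apart. To see this, write $x\in I_i$ and $y\in I_j$ as the means of independent random endpoints $X$ and $Y$ of these segments. Then $100<\EE|X-Y|^2\le|x-y|^2+50$.

Let $\cN_i$ be the family of squares of level $k$ at distance at most $2$ from $I_i$. It has at most $C_0$ members, where $C_0$ is absolute. They are all good, so each contains at most one obstacle. Also, $\cN_i\cap\cN_j=\emptyset$ when $|i-j|\ge3$. Call $i$ \emph{loaded} if some square of $\cN_i$ contains an obstacle. By Lemma \ref{lem:bad}, this has probability at most $q=2C_0N^2p_{k+1}$, and these events are independent for indices that are pairwise at least $3$ apart.

\emph{Step 2: displacement.} Let $i_1<\cdots<i_n$ be the loaded indices. If there are none, take $\tilde\gamma=\sigma$. For each $a\ge0$ with $6a+7\le n$, put $D_a=i_{6a+7}-i_{6a+1}$. Select the longest of the six gaps $(i_b,i_{b+1})$ with $6a+1\le b\le6a+6$. It satisfies $i_{b+1}-i_b\ge D_a/6$. The selected gaps divide the loaded indices into groups of at most $11$ members.

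For each group, choose a vector $v$ with $|v|\le1$ such that, for every $i$ in the group, both $I_i+v$ and $I_i-v$ are at distance at least $N^{-1/2}$ from all obstacles. This is possible for large $N$. Indeed, only the obstacles inside squares of $\cN_i$ matter, so there are at most $11C_0$ relevant pairs of a segment and an obstacle. Each pair excludes a set of vectors $v$ of area at most $CN^{-1/2}$, with $C$ absolute.

Parametrise $\sigma$ by arc length, and define a function $h$ with values in the unit disc as follows. From the first to the last segment of a group, $h$ equals the vector of that group. It is constant before the first group and after the last one. Consider the gap $(i_b,i_{b+1})$ selected for $a$.
\begin{itemize}
\item If $i_{b+1}-i_b\ge3$, the segments strictly inside the gap have total length at least $i_{b+1}-i_b\ge D_a/6$. We interpolate $h$ linearly along them. This contributes at most $24/D_a$ to $\int|h'|^2$.
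\item Otherwise $D_a\le12$, and we let $h$ jump to its next value at the vertex $z=z_{i_b}$.
\end{itemize}
An unloaded segment is more than $2$ away from all obstacles. Hence all points of $\sigma+h$ and $\sigma-h$, including the one-sided limits at the jumps, are at distance at least $N^{-1/2}$ from all obstacles.

At a jump of either path, we must join two such points $x,x'$ of the disc $\overline B(z,1)$. At most $C_0$ obstacles lie within distance $2$ of $z$. The $20/N$-neighbourhood of each is seen from $x$ and from $x'$ under an angle of at most $CN^{-1/2}$. For large $N$, there is thus a point $w\in\overline B(z,1)$ such that $[x,w]\cup[w,x']$ avoids these neighbourhoods. We insert this path, whose length is at most $4$.

We have obtained two $(k+1)$-safe paths within distance $1$ of $\sigma$. Let $\tilde\gamma$ be the shorter one. Since $\frac12(|\sigma'+h'|+|\sigma'-h'|)\le1+\frac12|h'|^2$, we get
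\[|\tilde\gamma|\le|\gamma|+48\sum_a\frac1{D_a}.\]

\emph{Step 3: the expected cost.} The terms with $D_a>1/q$ add up to at most $nq$, which has expectation at most $Mq^2$. Every other term corresponds to a triple of loaded indices $(i_{6a+1},i_{6a+4},i_{6a+7})$ that are pairwise at least $3$ apart, with diameter $D_a\le1/q$. In $\{1,\ldots,M\}$ there are at most $MD$ triples of diameter $D$. These terms therefore have total expectation at most
\[\sum_{1\le D\le1/q}MD\cdot\frac{q^3}{D}\le Mq^2.\]
As $M\le|\gamma|$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
A curve has positive $\cH^1$ measure, so the first assertion follows from Theorem \ref{thm:main}(1).

Suppose that $S_1<\infty$. Let $k_0$ be large, and let $\gamma_{k_0}$ be a fixed segment of length $10s_{k_0}$ through the centre of the unit square. It is $k_0$-safe with probability at least $1-Cp_{k_0}$. On this event, Lemma \ref{lem:step} produces successive $k$-safe paths $\gamma_k$, $k\ge k_0$. The iteration can always be continued, because the endpoints remain at least $6s_{k_0}$ apart and $\gamma_j$ lies within distance $7s_k$ of $\gamma_k$ for all $j\ge k$.

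Since $\sum_kp_k^2<\infty$, the expected lengths of the $\gamma_k$ are bounded. By Fatou's lemma, $\liminf_k|\gamma_k|<\infty$ almost surely. The Arzel\`a--Ascoli theorem gives a subsequence converging to a rectifiable curve $\Gamma$ with distinct endpoints. For every $k\ge k_0$, this curve is at distance at least $13s_k$ from all marked squares of level $k$.

A ball of large level $k$ that meets $\Gamma$ would mark a square within distance $s_k$ of $\Gamma$. Hence $\Gamma$ meets only finitely many of the $G_n$, and $E\cap\Gamma=\emptyset$. Finally, we let $k_0\to\infty$ and use $p_{k_0}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
The case $m=1$ is contained in Theorem \ref{thm:curves}. If $m\ge3$, then $\sum_nl_n^d<\infty$. By the Borel--Cantelli lemma and Fubini's theorem, $E$ then almost surely misses almost every point of a fixed coordinate $m$-plane. It remains to treat $m=2$, where $d\ge3$.

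By Lemma \ref{lem:series}, $\sum_k\Phi_2(\Lambda_k)<\infty$, and in particular $\Lambda_k\to0$. Put
\[\rho_k=r_k\Lambda_k^{-1/4},\qquad T_k=\log\frac{\rho_k}{2r_k}.\]
Then $\rho_k\to0$ by \eqref{slow}, and $T_k\asymp\log(1/\Lambda_k)\to\infty$ for large $k$. Fix a smooth function $\chi\colon\R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $x\in\R^2$, define
\[\chi_k(x)=\chi\big(T_k^{-1}\log(|x|/2r_k)\big).\]
This function equals $1$ for $|x|\le2r_k$, vanishes for $|x|\ge\rho_k$, and satisfies
\begin{equation}\label{bump}
\int|\nabla\chi_k|^2\le\frac C{T_k},\qquad\|\nabla^2\chi_k\|_\infty\le\frac C{T_kr_k^2}.
\end{equation}

Write the points of $\T^d$ as $(x,y,y')\in\T^2\times\T\times\T^{d-3}$. Let $k_0$ be large. We define smooth functions $g_k\colon\T^2\to\R$, starting with $g_k=0$ for $k\le k_0$. Given $g_k$, where $k\ge k_0$, call a centre $(x,y,y')$ of scale $k$ \emph{near} if
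\[|y-g_k(x)|\le5r_k\qquad\text{and}\qquad|y'|\le2r_k.\]
Call a near centre \emph{isolated} if no other near centre of scale $k$ has its first component within distance $2\rho_k$ of $x$. With independent fair signs $\epsilon_k$, put
\[h_k=10r_k\epsilon_k\sum_{(x,y,y')\text{ isolated}}\chi_k(\cdot-x),\qquad g_{k+1}=g_k+h_k.\]
The terms of this sum have disjoint supports. Hence $g=\lim_kg_k$ exists and $|g-g_k|\le20r_k$. For large $k_0$, \eqref{bump} also gives $\|\nabla^2g_k\|_\infty\le1/(8r_k)$.

The function $g_k$ is independent of the centres of scale at least $k$. Given the earlier scales and signs, a centre of scale $k$ is near and has its first component in a given set $D\subset\T^2$ with probability $Cr_k^{d-2}\cL(D)$.

Fix $z\in\T^2$. The sequence $\nabla g_k(z)$ is a martingale, and
\[\EE|\nabla h_k(z)|^2\le Cr_k^2\,n_kr_k^{d-2}\int|\nabla\chi_k|^2\le C\Phi_2(\Lambda_k).\]
Call $z$ \emph{flat} if $|\nabla g_k(z)|\le1/4$ for all $k$. By Doob's inequality, $z$ fails to be flat with probability at most $C\sum_{k\ge k_0}\Phi_2(\Lambda_k)$. If $z$ is flat, the bound on $\nabla^2g_k$ yields
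\begin{equation}\label{flat}
|g_k(x)-g_k(z)|\le r_k\qquad\text{whenever }|x-z|\le2r_k.
\end{equation}
Choosing $k$ with $r_k<|x-z|\le2r_k$, we conclude that $g$ is $41$-Lipschitz on the set of flat points.

Suppose now that $z$ is flat and that $(z,g(z),0)$ lies in a ball of scale $k\ge k_0$ with centre $\xi=(x,y,y')$. Then $|y-g(z)|\le2r_k$, and by \eqref{flat},
\begin{equation}\label{close}
|x-z|\le2r_k,\qquad|y'|\le2r_k,\qquad|y-g_k(x)|\le23r_k.
\end{equation}
We claim that there is a near centre other than $\xi$, of some scale $j\in[k,k+4]$, whose first component is within distance $3\rho_j$ of $z$. Suppose not. Then $h_j(z)=0$ for $k<j\le k+4$, so $|g(z)-g_{k+1}(z)|\le r_k$. If $\xi$ is near, it is isolated and $|h_k(z)|=10r_k$. If $\xi$ is not near, then $h_k(z)=0$. In both cases \eqref{flat} gives $|y-g(z)|\ge3r_k$. This contradiction proves the claim.

The probability that there are a centre of scale $k$ satisfying \eqref{close} and a second centre as in the claim is at most
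\[C\lambda_k\sum_{j=k}^{k+4}\lambda_j(\rho_j/r_j)^2\le C\Lambda_k^{3/2}\le C\Phi_2(\Lambda_k).\]
Let $A$ be the set of flat points $z$ such that $(z,g(z),0)$ lies in no ball of scale at least $k_0$. By Fubini's theorem and Markov's inequality,
\[\PP\big(\cL(A)<1/2\big)\le C\sum_{k\ge k_0}\Phi_2(\Lambda_k),\]
which tends to zero as $k_0\to\infty$. If $\cL(A)\ge1/2$, choose a compact set $A'\subset A$ of positive measure. Then $F=\{(z,g(z),0):z\in A'\}$ is a compact subset of a Lipschitz graph, $\cH^2(F)>0$, and $E\cap F=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In the first example, the terms of $S_1$ are $n^{-1}(\log n)^{-2a}$ for large $n$. In the second, the terms of $S_2$ are comparable to $(n\log n)^{-1}(\log\log n)^{-b-1}$. The assertions follow from Theorems \ref{thm:curves} and \ref{thm:main} and the criterion $\sum_nl_n^d=\infty$ for full measure.
\end{proof}

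\end{document}
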